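\documentclass{article}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{a4wide}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\HH{\mathcal{H}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}

\title{Quadratic representations of the mapping class groups\\ of genus at least 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract.} We classify the irreducible complex projective representations of the mapping class group of a surface of genus at least 3, closed or with one boundary component, in which a nonseparating Dehn twist satisfies a quadratic relation. We assume neither unitarity nor any bound on the dimension. The ratio of the two roots of the relation turns out to be a root of unity of order at most 5. Hence the one-parameter family that Jones obtained from Hecke algebras in genus 2 has no analogue in higher genus, and the Fibonacci representations are the only ones with infinite image in which a twist is diagonalizable with two eigenvalues.

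\section{Introduction}

In 1987 V. Jones used the Iwahori--Hecke algebra of the braid group on 6 strands to construct a 5-dimensional representation of the mapping class group of the closed surface of genus 2 (see \cite{Jo}, \S10). A nonseparating Dehn twist acts in it with two eigenvalues, whose ratio is a free parameter. The construction relies on the fact that this group is a quotient of a braid group, and in higher genus it only gives representations of the hyperelliptic subgroup.

This leaves open the following problem: for $g\geq3$, which representations of the whole mapping class group satisfy a Hecke relation, and for which parameters? M. Matsumoto, K. Nishiyama and M. Yano approached it through the Artin groups that map onto mapping class groups, and found a reflection representation that descends (see \cite{MNY}). By a result of M. Bridson, the eigenvalues of a twist in a finite-dimensional representation are roots of unity (see \cite{Bri} and \cite{Fu}, \S1.2), but the resulting bound on their order depends on the dimension.

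The closest recent results need additional hypotheses. T. Brevidelli determined the modules in which $(T_a-1)(T_b-1)=0$ for the twists along any two disjoint or equal nonseparating curves; the only nontrivial irreducible one is the first homology (see \cite{Bre}). I. Kim and X. Wan proved that irreducible representations of dimension polynomial in $g$ factor through the symplectic group for large $g$ (see \cite{KW}). For diagonalizable twists, P. Godfard proved that the Fibonacci representations are locally rigid (see \cite{Go}), and A. Schopieray classified the modular fusion categories with fewer than four distinct twists (see \cite{Sc}). In this paper we solve the problem for irreducible representations, with no hypothesis other than the quadratic relation.

Let $\Sigma$ be a compact oriented surface of genus $g\geq 3$ with one boundary component, let $\Gamma=\Mod(\Sigma)$, and let $\tau_c$ be the Dehn twist along a curve $c$. Let $V$ be a complex vector space, possibly of infinite dimension. We call a projective representation $\rho:\Gamma\rightarrow PGL(V)$ \emph{quadratic} if, for $c$ nonseparating, the lifts of $\rho(\tau_c)$ to $GL(V)$ have a minimal polynomial of degree 2. The ratio $t$ of its roots is well defined up to inversion. We denote by $k\in\{1,2,\dots,\infty\}$ the multiplicative order of $t$, and by $\phi$ the golden ratio. Our main result is the following; the representations that it names are recalled in section \ref{last}.

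\begin{thm}\label{main}
Every irreducible quadratic representation of $\Gamma$ has $k\leq5$. Up to equivalence, these representations are exactly the following.
\begin{itemize}[leftmargin=1.4cm]
\item[$k=1$:] The primitive parts $P_i$ of $\bigwedge^iH_1(\Sigma;\CC)$, for $1\leq i\leq g$.
\item[$k=2$:] The nontrivial irreducible projective representations of $\Sp_{2g}(\FF_2)$.
\item[$k=3$:] For each primitive cube root of unity, the Weil representations $W^{\pm}$ of dimensions $(3^g\pm1)/2$ and an affine Weil representation $W^{\circ}$ of dimension $3^g$.
\item[$k=4$:] For each primitive fourth root of unity, the theta representation $\Theta$ of dimension $2^g$.
\item[$k=5$:] For each primitive fifth root of unity, the Fibonacci representations $F^0$ and $F^2$, of dimensions $5^{(g-1)/2}(\phi^{g-1}+\phi^{1-g})$ and $5^{(g-1)/2}(\phi^{g}-\phi^{-g})$.
\end{itemize}
For the closed surface of genus $g$ the list is the same, except that $F^2$ is omitted and that $W^{\circ}$ appears only if $g\equiv1\pmod 3$.
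\end{thm}

\begin{cor}\label{maincor}
Every finite-dimensional quadratic representation of $\Gamma$, irreducible or not, has $k\leq5$. An irreducible projective representation of $\Gamma$ with infinite image, in which a nonseparating twist is diagonalizable with two eigenvalues, is a Fibonacci representation.
\end{cor}

The proof has two parts. First, the chain relation expresses the full twist of a braid subgroup through two commuting Dehn twists, and we compare this with the central characters of the Hecke algebra. The full twist already plays such a role in \cite{Jo}, and central characters are combined with modules of defect zero in the study of the braid group on 3 strands in \cite{Ch}, \S5. For $k\geq3$ the comparison gives $k\leq5$ and the Temperley--Lieb relation. Second, we cut the handles one at a time and show that no information is lost. Here we work with the images of products of operators $T_a-1$, as is done in \cite{KW}.

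\section{Preliminaries}

We refer to \cite{FM} for the standard relations between Dehn twists and for the change of coordinates principle. Two curves are \emph{dual} if they meet transversally in one point. A neighbourhood of a chain $(a,b,c)$ of three curves is a two-holed torus, whose boundary curves $d,d'$ satisfy $(\tau_a\tau_b\tau_c)^4=\tau_d\tau_{d'}$. We call the chain \emph{standard} if $d$ and $d'$ are nonseparating in $\Sigma$. A \emph{lantern} is a four-holed sphere with boundary curves $w_1,\dots,w_4$ and interior curves $x,y,z$ such that $\tau_x\tau_y\tau_z=\tau_{w_1}\cdots\tau_{w_4}$. We call it \emph{standard} if its complement in $\Sigma$ is connected, in which case its seven curves are nonseparating. The group $\Gamma$ is transitive on standard chains and on standard lanterns.

We fix a chain $c_1,\dots,c_{2g}$ and from now on $d,d'$ denote the boundary curves of $(c_1,c_2,c_3)$. The twists along $c_1,\dots,c_{2g},d$ generate $\Gamma$. By Wajnryb's theorem, defining relations are given by the braid and commutation relations, the relation of one standard chain and the relation of one standard lantern, where all twists are written as conjugates of generators (see \cite{FM}, theorem 5.3). We also use the following fact (see \cite{FM}, \S4.4 and \cite{LP}, \S2).
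\begin{itemize}[leftmargin=1cm]
\item[(G)] If $S$ is a compact connected surface of positive genus with boundary, then $\Mod(S)$ is generated by the twists along finitely many nonseparating curves, any two of which are disjoint or dual, together with the twists along all the boundary components but one.
\end{itemize}

Let $\rho$ be a quadratic representation with $k\neq2$, and choose one of the two ratios $t$. For $c$ nonseparating, let $T_c$ be the lift of $\rho(\tau_c)$ that satisfies
\begin{equation}\label{quad}(T_c-1)(T_c-t)=0.\end{equation}
It is unique because $t\neq-1$. Hence $FT_cF^{-1}=T_{f(c)}$ for every $f\in\Gamma$ and every lift $F$ of $\rho(f)$. In particular the $T_c$ satisfy the braid and commutation relations exactly, and there are scalars $\kappa$ and $\lambda$ such that
\begin{equation}\label{const}(T_{c_1}T_{c_2}T_{c_3})^4=\kappa\, T_dT_{d'},\qquad T_xT_yT_z=\lambda\, T_{w_1}T_{w_2}T_{w_3}T_{w_4},\end{equation}
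with the same $\kappa$ for every standard chain and the same $\lambda$ for every standard lantern. We set $e_c=T_c-1$, $T_i=T_{c_i}$ and $e_i=e_{c_i}$. Note that $T_c$ acts by $t$ on $e_cV$. By \emph{exchanging the eigenvalues} we mean replacing $T_c$ by $t^{-1}T_c$ and $t$ by $t^{-1}$. Wajnryb's theorem has the following immediate consequence.

\begin{lem}\label{waj}
If $\kappa=\lambda=1$, then $\tau_c\mapsto T_c$ is a linear representation of $\Gamma$. If $V$ and $V'$ have the same $t$, $\kappa$ and $\lambda$, then the operators $T_c\oplus T'_c$ define a projective representation on $V\oplus V'$.
\end{lem}

If $V$ is irreducible, it has at most countable dimension, so Schur's lemma applies. Moreover $T_1\neq T_2$ in this case, since otherwise all the generators would act in the same way and $V$ would be a line.

Let $\HH_n$ be the quotient of the group algebra of the braid group on $n$ strands by the relation (\ref{quad}) on its generators. This is the Iwahori--Hecke algebra with parameter $q=-t$, and each chain of $n-1$ curves makes $V$ an $\HH_n$-module. We label the Specht modules $S^{\mu}$ so that the generators act by $t$ on $S^{(n)}$ and by $1$ on $S^{(1^n)}$. Exchanging the eigenvalues transposes the labels. We need the following facts (see \cite{Mathas}, chapters 3, 5 and 6).
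\begin{itemize}[leftmargin=1cm]
\item[(H1)] Every simple module is a composition factor of some $S^{\mu}$. The full twist $D_n=(T_1\cdots T_{n-1})^n$ acts on $S^{\mu}$ by $q^{n(n-1)/2+c(\mu)}$, where $c(\mu)$ is the sum of the contents of the boxes of $\mu$.
\item[(H2)] If the order of $q$ exceeds $n$, then $\HH_n$ is semisimple and its simple modules are the $S^{\mu}$. For all $q$, the branching rule and Young's rule hold for Specht modules in the Grothendieck group.
\item[(H3)] If no hook length of $\mu$ is divisible by the order of $q$, then $S^{\mu}$ is simple.
\end{itemize}
The values of $D_3$ and $D_4$ are therefore
\begin{equation}\label{table}
\begin{array}{c|ccc|ccccc}
\mu&(3)&(2,1)&(1^3)&(4)&(3,1)&(2,2)&(2,1,1)&(1^4)\\ \hline
D_n&t^6&-t^3&1&t^{12}&t^8&t^6&t^4&1
\end{array}
\end{equation}

\begin{lem}\label{calc}
Let $a,b$ be dual curves, set $\sigma=(T_aT_b)^3$ and let $v\in e_aV$.
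\begin{itemize}[leftmargin=0.8cm]
\item[(i)] $e_ae_be_a+te_a=e_be_ae_b+te_b$.
\item[(ii)] If $e_ae_bv=-tv$, then $T_aT_bv=e_bv$ and $\sigma v=-t^3v$.
\item[(iii)] If $t=1$, then $\sigma v=v+2e_ae_bv$ and $\sigma^2v=v$.
\item[(iv)] Let $(a,b,c)$ be a chain and set $X=T_bT_aT_cT_b$. Then $(T_aT_bT_c)^4=(T_aT_cX)^2=\sigma T_c\sigma T_cT_a^{-2}$. If $v\in e_ae_cV$ and $e_ae_bv=e_ce_bv=-tv$, then $Xv=-tv$ and $(T_aT_bT_c)^4v=t^6v$.
\end{itemize}
\end{lem}
\begin{proof}
For (i) we expand the braid relation, using $e_a^2=(t-1)e_a$. For (ii) we have $T_aT_bv=tv+e_bv+e_ae_bv=e_bv$ and $T_aT_be_bv=te_bv-t^2v$, whence $(T_aT_b)^3v=-t^3v$.

In (iii) we have $e_av=0$, so that $e_bv+e_be_ae_bv=0$ by (i). Expanding $\sigma=T_a^2T_bT_a^2T_b$ gives the first formula, and $(e_ae_b)^2v=-e_ae_bv$ gives the second.

The first identities of (iv) hold in the braid group, where $T_aT_cX$ is the half twist. Finally, by (ii) we have $Xv=T_bT_ce_bv=T_b(e_bv-tv)=-tv$.
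\end{proof}

This lemma uses only the braid relations and (\ref{quad}). We say that $V$ is \emph{Temperley--Lieb} if $e_ae_be_a=-te_a$ for dual curves $a,b$.

We now come to the cutting argument. Let $S$ be as in (G). Let $G$ be a central extension of $\Mod(S)$, with lifts $T_c$ of the nonseparating twists such that $FT_cF^{-1}=T_{f(c)}$ whenever $F$ lifts $f$. We consider $G$-modules in which (\ref{quad}) holds. Fix dual curves $a,b$ and let $G^a\subset G$ be the preimage of the group of mapping classes supported in the complement of $a$. We call a $G^a$-submodule $L\subset e_aM$ of a module $M$ \emph{admissible} if $e_ae_b$ acts on $L$ by $-t$.

\begin{prop}\label{cut}
Let $L\subset e_aM$ be admissible and nonzero.
\begin{itemize}[leftmargin=0.8cm]
\item[(i)] The $G$-module $N$ generated by $L$ is a sum of finitely many translates of $L$, and $e_aN=L$.
\item[(ii)] If $M$ is simple, then $e_aM=L$ and this is a simple $G^a$-module.
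\item[(iii)] If $M$ and $M'$ are simple and $L'\subset e_aM'$ is admissible and isomorphic to $L$, then $M\simeq M'$.
\end{itemize}
\end{prop}
\begin{proof}
The stabilizer of $a$ in $G$ is generated by $G^a$ and $(T_aT_b)^3$, so it preserves $L$ by lemma \ref{calc}(ii). We can therefore define $L(x)=FL$ for every nonseparating curve $x$, where $F\in G$ is any element that takes $a$ to $x$. If $x$ and $y$ are disjoint, then $T_yL(x)=L(x)$. Since $\tau_a\tau_b(a)=b$, lemma \ref{calc}(ii) gives $e_bL(a)=L(b)$. By a change of coordinates,
$$e_yL(x)=L(y)\quad\text{whenever $x$ and $y$ are dual.}$$
Let $x_1,\dots,x_r$ be the curves of (G), chosen with $x_1=a$. By these two rules $L(x_1)+\dots+L(x_r)$ is stable under every $T_{x_i}$. It is also stable under the kernel of the extension and the lifts of boundary twists, so it equals $N$.

We have $e_aL(a)\subset L$, and $e_aL(x_i)=L$ if $x_i$ is dual to $a$. In the remaining case $x_i$ is disjoint from $a$, and we choose a curve $y$ dual to both. Then
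$$e_aL(x_i)=e_ae_{x_i}L(y)=e_{x_i}e_aL(y)=e_{x_i}L\subset L.$$
This proves (i). Part (ii) follows, since every nonzero $G^a$-submodule of $L$ is admissible and generates $M$.

For (iii), the graph $L''$ of an isomorphism $L\rightarrow L'$ is admissible in $M\oplus M'$. The module $N$ that it generates satisfies $e_aN=L''$, so $N$ contains neither $M$ nor $M'$. Hence $N$ meets both trivially and projects isomorphically onto both.
\end{proof}

We fix disjoint curves $a_1,\dots,a_g$ with connected complement, and let $S_j$ be the surface obtained by cutting $\Sigma$ along $a_1,\dots,a_j$. It has genus $g-j$. The two boundary components $p_i,p_i'$ that come from $a_i$ are called \emph{partner holes}. We denote by $G_j$ the pullback to $\Mod(S_j)$ of the extension $GL(V)\rightarrow PGL(V)$. Then
$$V_j=e_{a_1}\cdots e_{a_j}V$$
is a $G_j$-module, and proposition \ref{cut} applies with $G=G_j$, $a=a_{j+1}$ and $G^a$ the image of $G_{j+1}$.

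\section{The parameter of the quadratic relation}

In this section $V$ is irreducible and $3\leq k\leq\infty$. The $T_c$ are then diagonalizable, and by (\ref{const})
\begin{equation}\label{window}\text{the eigenvalues of $D_4$ on $V$ belong to }\{\kappa,\kappa t,\kappa t^2\}.\end{equation}
If $n\leq7$ and $\HH_n$ is semisimple, we say that a partition $\mu$ of $n$ \emph{occurs} if $S^{\mu}$ is a summand of $V$ for the chain $c_1,\dots,c_{n-1}$. The operator of lemma \ref{calc}(i) has its image in $e_aV\cap e_bV$, where both twists act by $t$. Hence $V$ is Temperley--Lieb as soon as $(3)$ does not occur.

\begin{lem}\label{even}
If $k$ is even or infinite, then $k=4$ and neither $(3)$ nor $(1^3)$ occurs.
\end{lem}
\begin{proof}
By (\ref{table}) the eigenvalues of $D_4$ are powers of $t^2$, and $t$ is not such a power. Hence either $t$ is the only eigenvalue of $T_dT_{d'}$, or it is not an eigenvalue. In other words $T_{d'}=tT_d^{-1}$ or $T_{d'}=T_d$, and the same holds for every standard chain.

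We claim that $D_3^2$ is a scalar. It is a lift of $\rho(\tau_s)$, where $s$ bounds a neighbourhood of $c_1\cup c_2$. Choose a three-holed torus containing $c_1,c_2,c_3$, whose boundary curves $x_1,x_2,x_3$ are nonseparating in $\Sigma$. The curves $s,x_1,x_2,x_3$ bound a lantern. Its interior curve $y_i$ that surrounds $s$ and $x_i$ cobounds a two-holed torus with $x_i$, so $T_{y_i}$ is proportional to $T_{x_i}^{\pm1}$. By the lantern relation $D_3^2$ is proportional to a product of powers of the $T_{x_i}$, and thus commutes with $T_3$. It clearly commutes with the other generators, and the claim follows.

Suppose that $k=6$. Then $D_3$ is unipotent by (\ref{table}), so $D_3=1$, and lemma \ref{calc}(iv) gives $D_4=T_3^2T_1^{-2}$. Conjugating by the half twist we get $D_4=T_1^2T_3^{-2}$, whence $T_1^4=T_3^4$. So $T_3^4$ commutes with $T_4$. By a change of coordinates it commutes with the twist along every curve dual to $c_3$, hence with all the generators. This forces $t^4=1$, a contradiction.

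Thus $t^6\neq1$ and $\HH_3$ is semisimple. The partition $(2,1)$ occurs since $T_1\neq T_2$. Hence $D_3^2=t^6$, which excludes $(3)$ and $(1^3)$. If $k\neq4$, then $\HH_4$ is semisimple and $(2,2)$ is the only partition of 4 that can occur. In that case $T_1=T_3$, so $T_3$ commutes with $T_4$, and the braid relation gives $T_3=T_4$. This contradicts $T_1\neq T_2$.
\end{proof}

For $k$ odd, $q$ has order $2k\geq6$, so that $\HH_5$ is semisimple.

\begin{lem}\label{outside}
Let $k$ be odd. If $(3)$ occurs and no partition of 5 with at most two rows occurs, then $\kappa=1$. If $(1^3)$ occurs and no partition of 5 with at most two columns occurs, then $\kappa=t^{10}$.
\end{lem}
\begin{proof}
In the first case the subspace $U$ on which $T_1=T_2=t$ is nonzero. It is stable under the lifts of the mapping classes supported outside a neighbourhood of $c_1\cup c_2$. By Young's rule, a nonzero vector with $T_1=T_2=T_4=t$ would generate an $\HH_5$-module whose summands are among $S^{(5)},S^{(4,1)},S^{(3,2)}$. Hence $T_4=1$ on $U$, and then $T_c=1$ on $U$ for every curve $c$ that is nonseparating in the complement of this neighbourhood. This complement has genus at least 2, so it contains a standard chain whose five curves are of this kind. This gives $\kappa=1$. In the second case the same argument gives $t^{12}=\kappa t^2$.
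\end{proof}

\begin{lem}\label{odd}
If $k\geq5$ is odd, then $k=5$ and, up to exchanging the eigenvalues, $(3)$ does not occur.
\end{lem}
\begin{proof}
The algebra $\HH_7$ is semisimple. Since $T_1\neq T_2$, some partition $\nu$ of 7 other than $(7)$ and $(1^7)$ occurs, and so do all the partitions that it contains. If its first row has length at least 4, it contains $(4)$ and $(3,1)$. If its first column has length at least 4, it contains $(1^4)$ and $(2,1,1)$. Otherwise $\nu$ is $(3,3,1)$ or $(3,2,2)$, and it contains $(3,1)$, $(2,2)$ and $(2,1,1)$. In all cases $D_4$ has two eigenvalues of ratio $t^4$. By (\ref{window}) we get $t^4\in\{1,t^{\pm1},t^{\pm2}\}$, that is $k=5$.

In the third case the exponents $8,6,4$ are not three consecutive residues modulo 5, contrary to (\ref{window}). Up to exchanging the eigenvalues we are therefore in the second case. Then $1$ and $t^4$ are eigenvalues of $D_4$, and $\kappa\in\{t^3,t^4\}$. If $\kappa=t^4$, then (\ref{window}) excludes $(4)$ and $(3,1)$, hence also $(3)$. If $\kappa=t^3$, it excludes $(4)$ and $(2,2)$, hence all partitions of 5 with at most two rows. Since $\kappa\neq1$, lemma \ref{outside} then excludes $(3)$.
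\end{proof}

\begin{lem}\label{three}
If $k=3$ then, up to exchanging the eigenvalues, $(3)$ does not occur.
\end{lem}
\begin{proof}
We first exclude $(3,1,1)$. A neighbourhood of the chain $c_1,c_2,c_3,c_4,d$ has two boundary curves. One bounds a disc, and the other bounds a neighbourhood of $c_1\cup\dots\cup c_4$. By the chain relations, the full twist of the corresponding action of $\HH_6$ is a scalar multiple of $D_5^2$ (this is one of the relations of \cite{Mat}). Suppose that a partition $\mu$ of 5 occurs. Then $S^{\mu}$ lies in a simple $\HH_6$-subquotient of $V$, which is a composition factor of some $S^{\nu}$ with $\nu\supset\mu$. By (H1), the residue of $c(\nu)-2c(\mu)$ modulo 6 is the same for all the pairs $(\mu,\nu)$ obtained in this way. The possible values of this integer are
$$\begin{array}{c|cccc}
\mu&(5)&(4,1)&(3,2)&(3,1,1)\\ \hline
c(\nu)-2c(\mu)&-5,\,-11&\ -1,\,-5,\,-7&\ 1,\,-1,\,-4&\ 3,\,0,\,-3
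\end{array}$$
and their negatives for the transposed partitions. They are divisible by 3 exactly when $\mu=(3,1,1)$. So if $(3,1,1)$ occurs, no other partition of 5 does. Both parts of lemma \ref{outside} then apply and give $1=t^{10}$, which is false.

Hence $V=V_+\oplus V_-$ as an $\HH_5$-module, where $V_+$ collects the partitions with at most two rows and $V_-$ those with at most two columns. We show that $V_+$ is stable under all the generators. This is clear except for $T_5$ and $T_d$, each of which extends the action of $\HH_5$ to $\HH_6$. The $\HH_6$-module generated by a summand $S^{\mu}$ of $V_+$ is a quotient of the induced module, so its composition factors are factors of modules $S^{\nu}$ with $\nu\supset\mu$. The module $S^{(3,2,1)}$ is simple by (H3) and its restriction contains $S^{(3,1,1)}$, so it does not contribute. No other $\nu\supset\mu$ contains a partition of 5 with at most two columns. Hence the generated module lies in $V_+$.

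By irreducibility $V=V_+$ or $V=V_-$, and up to exchanging the eigenvalues $V=V_-$.
\end{proof}

Together, these lemmas prove the following.

\begin{thm}\label{TL}
An irreducible quadratic representation with $k\geq3$ has $k\in\{3,4,5\}$, and it is Temperley--Lieb for one of the two choices of $t$. If $k=4$, it is Temperley--Lieb for both choices.
\end{thm}

\section{The Temperley--Lieb representations}

In this section $V$ is irreducible and Temperley--Lieb, with $k\in\{3,4,5\}$. We call the largest $j\leq g$ with $V_j\neq0$ the \emph{depth} of $V$; it is at least 1. By proposition \ref{cut}(ii), $V_i$ is a simple $G_i$-module for every $i\leq j$. Our aim is to recover $V$ from $V_j$.

\begin{lem}\label{line}
The depth $j$ is $g$ or $g-1$, and it is $g$ if $k=4$. If $j=g-1$, then $\kappa\in\{t^{-1},t^{-2}\}$. In all cases $V_j$ is a line.
\end{lem}
\begin{proof}
Suppose first that $j<g$. Since $V_{j+1}=0$, we have $T_c=1$ on $V_j$ for every nonseparating curve $c$ of $S_j$. In particular $(1^3)$ occurs, so $k\neq4$ by lemma \ref{even}. Choose a two-holed torus in $S_j$ having the hole $p_1$ as one boundary component. It carries a standard chain, and the chain relation on $V_j$ reads $1=\kappa t\eta'$, where $\eta'\in\{1,t\}$ is an eigenvalue of the twist along the other boundary curve. Thus $\kappa\in\{t^{-1},t^{-2}\}$, and $\kappa\neq1$. If $S_j$ had genus at least 2, a standard chain whose five curves are nonseparating in $S_j$ would give $\kappa=1$. Hence $j=g-1$. By (G), the group $G_j$ acts on $V_j$ by scalars, so $V_j$ is a line.

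Suppose now that $j=g$. We view $S_g$ as a disc whose holes are in convex position, in the cyclic order $p_1',p_1,p_2,p_2',p_3,p_3',\dots$ Its mapping class group is generated by the twists along the holes and along the curves $[u,w]$ that surround the segment between two holes $u,w$. The segment $p_ip_i'$ closes up to a curve $b_i$ dual to $a_i$. By lemma \ref{calc}(ii), $\sigma_i=(T_{a_i}T_{b_i})^3$ acts on $V_g$ by $-t^3$. It lifts a half twist that exchanges $p_i$ and $p_i'$, and $\sigma_i^2$ lifts the twist along $[p_i,p_i']$. Conjugation by $\sigma_i^{\pm1}$ shows that $T_{[p_i,w]}=T_{[p_i',w]}$ on $V_g$ for every other hole $w$.

Hence each of the generators acts on $V_g$ either as a scalar, or as some $T_{[u,w]}$ with $u,w\notin\{p_1,p_2\}$. Since $p_1$ and $p_2$ are adjacent, $T_{[p_1,p_2]}$ commutes with all of these, so it is a scalar on $V_g$. By a change of coordinates preserving $\{a_1,\dots,a_g\}$, so is $T_{[u,w]}$ whenever $u,w$ are not partners. Again $G_g$ acts by scalars.
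\end{proof}

Since $j\geq2$, there are curves in $S_j$ that cut off a pair of pants with two holes that are not partners. They are all equivalent under the mapping classes that preserve $\{a_1,\dots,a_j\}$. Their twists therefore act on $V_j$ by one and the same scalar $\eta\in\{1,t\}$.

\begin{prop}\label{constants}
We have $\kappa=t^6\eta^{-2}$ and $\lambda=\eta^{-1}$. If $j=g-1$ or $k=5$, then $\eta=t$.
\end{prop}
\begin{proof}
Let $v$ span $V_j$. Take a curve $b$ dual to $a_1$ and $a_2$ and disjoint from the other $a_i$. The twists along both boundary curves of the chain $(a_1,b,a_2)$ act on $v$ by $\eta$. By lemma \ref{calc}(iv) we get $t^6=\kappa\eta^2$. For the rest of the statement we distinguish two cases.
\begin{itemize}[leftmargin=*]
\item \underline{$j=g-1$}: Here $k\in\{3,5\}$ and $\eta^2\in\{t^7,t^8\}$ by lemma \ref{line}, so $\eta=t$. Choose a lantern in $S_j$ bounded by $p_1$, $p_2$ and two nonseparating curves of $S_j$. It is standard. One interior curve surrounds $p_1$ and $p_2$, and the other two are nonseparating in $S_j$. Hence $\eta=\lambda t^2$, that is $\lambda=\eta^{-1}$.

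\item \underline{$j=g$}: The chain $(a_1,b_1,[p_1,p_2])$ is bounded by $a_2$ and by a curve surrounding $p_1',p_1,p_2$. The twist along the latter acts on $v$ by some $\eta'\in\{1,t\}$. By the second expression of lemma \ref{calc}(iv), the chain relation gives $t^4\eta^2=\kappa t\eta'$, that is $\eta^4=t^3\eta'$. For $k=5$ this excludes $\eta=1$.

To compute $\lambda$, let now $b$ be dual to $a_1,a_2,a_3$ and disjoint from the other $a_i$. A neighbourhood of $a_1\cup a_2\cup a_3\cup b$ is a three-holed torus. It is the union of three pairs of pants, bounded by $a_i$, $a_l$ and a curve $d_{il}$ for $1\leq i<l\leq3$, and $T_{d_{il}}v=\eta v$. Let $Q$ be the union of the two pairs of pants adjacent to $a_2$. Its boundary curves $a_1,d_{12},d_{23},a_3$ span a subgroup of rank 3 in homology, so its complement is connected.

The chain $(a_1,b,a_3)$ is bounded by $d_{13}$ and by a curve $z\subset Q$, which separates $a_1,a_3$ from $d_{12},d_{23}$ and meets $a_2$ twice. The chain relation gives $t^6v=\kappa\eta T_zv$, so $T_zv=\eta v$. Let $y$ complete $a_2$ and $z$ to a lantern on $Q$.

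The mapping class $\xi=\tau_b\tau_{a_1}\tau_{a_3}\tau_b$ exchanges $a_1$ and $a_3$ and fixes $z,d_{12},d_{23}$. Thus $\xi(a_2)$ and $y$ are curves of $Q$ that meet $z$ twice and separate $a_3,d_{12}$ from $a_1,d_{23}$. Any two such curves differ by a power of $\tau_z$, so $y=\tau_z^n\xi(a_2)$ for some $n$. The line $V_g$ is preserved by $T_z$ and, by lemma \ref{calc}(iv), by the lift $X$ of $\xi$. Hence $T_yv=T_{a_2}v=tv$. The lantern relation now reads $t^2\eta=\lambda t^2\eta^2$. \qedhere
\end{itemize}
\end{proof}

\begin{thm}\label{unique}
The representation $V$ is determined up to equivalence by the triple $(t,j,\eta)$.
\end{thm}
\begin{proof}
Let $V'$ have the same triple. By proposition \ref{constants} it has the same $\kappa$ and $\lambda$, so $V\oplus V'$ is a projective representation by lemma \ref{waj}. We use the groups $G_i$ attached to this sum. For $i\leq j$, both $V_i$ and $V_i'$ are simple $G_i$-modules.

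We claim that the lines $V_j$ and $V'_j$ are isomorphic $G_j$-modules. If $j=g-1$, the group $G_j$ is generated by the scalars, the twists along the holes, which act by $t$, and the twists along nonseparating curves of $S_j$, which act by $1$. If $j=g$, it is generated by the scalars, the twists along the holes, the $\sigma_i^2$, which act by $t^6$, and the $T_{[u,w]}$ with $u,w$ not partners, which act by $\eta$. This proves the claim. By proposition \ref{cut}(iii) and descending induction, $V_i\simeq V_i'$ for all $i\leq j$, and $i=0$ gives the theorem.
\end{proof}

\begin{cor}\label{count}
Up to equivalence, $\Gamma$ has at most six irreducible quadratic representations with $k=3$, at most two with $k=4$ and at most eight with $k=5$.
\end{cor}
\begin{proof}
We apply theorems \ref{TL} and \ref{unique}. For $k=3$ there are two values of $t$, and $(j,\eta)$ is $(g,t)$, $(g,1)$ or $(g-1,t)$. For $k=4$ we may fix $t=\sqrt{-1}$, and $(j,\eta)$ is $(g,t)$ or $(g,1)$. For $k=5$ there are four values of $t$, and $(j,\eta)$ is $(g,t)$ or $(g-1,t)$.
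\end{proof}

\section{The unipotent representations}

In this section $k=1$, so that $e_c^2=0$ for every nonseparating curve $c$. We first remove the projective ambiguity.

\begin{lem}\label{linear}
We have $\kappa=\lambda=1$.
\end{lem}
\begin{proof}
Both $D_4$ and $T_dT_{d'}$ are unipotent, so $\kappa=1$. We next prove that
\begin{equation}\label{four}e_1e_3e_de_{d'}=0.\end{equation}
Consider $\HH_4$ with $t$ an indeterminate. Over $\CC(t)$, the element $e_1e_3$ has rank one on $S^{(4)}$, $S^{(3,1)}$ and $S^{(2,2)}$, and vanishes on the other two simple modules. The half twist $\Delta$ commutes with it and acts on the three images by $t^6$, $\pm t^4$ and $-t^3$, by (\ref{table}) and lemma \ref{calc}(iv). Hence $(\Delta-t^6)(\Delta\mp t^4)(\Delta+t^3)e_1e_3=0$. The generic Hecke algebra is free over $\CC[t^{\pm1}]$, so we may set $t=1$ in this identity, and we obtain $(D_4-1)^2e_1e_3=0$. On $V$ we have $(D_4-1)^2=(T_dT_{d'}-1)^2=2e_de_{d'}$, which gives (\ref{four}).

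Suppose that a nonzero subspace $U$ is stable under the seven twists of a standard lantern and is killed by $e_x$, where $x$ is an interior curve. Permuting the interior curves cyclically if necessary, we have $T_y=\lambda T_{w_1}\cdots T_{w_4}T_z^{-1}$ on $U$. The twists on the right commute and are unipotent, so $\lambda=1$. It remains to find such a subspace.

To the pair of pants bounded by $c_1,c_3,d$ we attach along $d$ a pair of pants lying outside the neighbourhood of $c_1\cup c_2\cup c_3$. Since $g\geq3$, we can do this so as to get a standard lantern $Q$. It has $d$ as an interior curve and $c_1,c_3$ as boundary curves, and it is disjoint from $d'$. We define $Q'$ in the same way, with the roles of $d$ and $d'$ exchanged. If $e_1e_3e_d\neq0$, we use $U=e_1e_3e_dV$ and $Q'$, by (\ref{four}). If $e_1e_3e_d=0$ but $e_1e_3\neq0$, we use $U=e_1e_3V$ and $Q$. If $e_1e_3=0$, then $e_1e_d=0$ by a change of coordinates, and we use $U=e_1V$ and $Q$.
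\end{proof}

By lemma \ref{waj} we may now regard $V$ as a linear representation of $\Gamma$, and $V_j$ as a module over $\Mod(S_j)$. The next lemma deals with genus zero.

\begin{lem}\label{planar}
Let $U$ be a nonzero module over the pure braid group $PB_m$. Assume that $(\tau_c-1)^2=0$ on $U$ for every curve $c$ that surrounds two or three points. Then $U$ has a nonzero fixed vector.
\end{lem}
\begin{proof}
We argue by induction on $m$, the case $m=1$ being trivial. Place $m-1$ points in a row and the last point $p$ below them. Let $\gamma_i$ be the segment from $p$ to the $i$-th point, let $x_i$ be the twist along the curve surrounding $\gamma_i$, and set $X_i=x_i-1$. The $x_i$ generate a normal subgroup $K$, and $PB_m=K\rtimes PB_{m-1}$, where $PB_{m-1}$ is supported above $p$. By induction there is a nonzero vector $\ell$ fixed by $PB_{m-1}$.

For $i<l$, let $w$ bound a neighbourhood of $\gamma_i\cup\gamma_l$, and let $c$ surround the arc obtained by pushing $\gamma_i\cup\gamma_l$ slightly upwards off $p$. Then $\tau_c\in PB_{m-1}$, and $\tau_c$ commutes with $x_r$ for $r<i$ and for $r>l$. By the lantern relation, $h=\tau_w\tau_c^{-1}$ is equal to $x_ix_l$ or to $x_lx_i$. If $\tau_c$ fixes a vector $v$, then
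\begin{equation}\label{anti}(X_iX_l+X_lX_i)v=(h+h^{-1}-2)v=(\tau_w+\tau_w^{-1}-2)v=0.\end{equation}

We claim that, for every set $I$ of indices, the vector $\ell_I=(\prod_{i\in I}X_i)\ell$ is independent of the order of the factors, up to sign. By induction on $|I|$ it depends up to sign only on the leftmost factor. If $i<l$ are consecutive elements of $I$, then $\tau_c$ fixes $\ell_{I\setminus\{i,l\}}$. By (\ref{anti}) the leftmost factors $X_i$ and $X_l$ thus give the same vector up to sign, and the claim follows.

Choose $I$ maximal with $\ell_I\neq0$. Then $X_i\ell_I=0$ for $i\notin I$ by maximality, and for $i\in I$ because $X_i^2=0$. So the space of $K$-fixed vectors is nonzero. It is stable under $PB_{m-1}$, and we apply the induction hypothesis to it.
\end{proof}

For $0\leq i\leq g-j$, let $P_i(S_j)$ be the primitive part of $\bigwedge^iH$, where $H$ is the first complex homology of the closed surface obtained by capping off $S_j$ with discs. This is a simple $\Mod(S_j)$-module, which is trivial for $i=0$. Let $j<g$ and $a=a_{j+1}$, let $b\subset S_j$ be dual to $a$, and write $H=\langle a,b\rangle\oplus H'$ orthogonally. For $\alpha\in\bigwedge H'$, the operator $e_a$ sends $b\wedge\alpha$ to $\pm a\wedge\alpha$ and kills $\alpha$, $a\wedge\alpha$ and $a\wedge b\wedge\alpha$. Hence $e_a^2=0$, and $e_aP_{i+1}(S_j)$ consists of the $a\wedge\alpha$ with $\alpha$ primitive of degree $i$. Since $e_ae_b(a\wedge\alpha)=-a\wedge\alpha$, we conclude that
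\begin{equation}\label{prim}e_aP_{i+1}(S_j)\text{ is admissible and isomorphic to }P_i(S_{j+1}).\end{equation}

\begin{thm}\label{unip}
For $0\leq j\leq g$, every nonzero $\Mod(S_j)$-submodule $U$ of $V_j$ contains a submodule isomorphic to some $P_i(S_j)$. In particular, if $V$ is irreducible, then $V\simeq P_i$ for some $1\leq i\leq g$.
\end{thm}
\begin{proof}
We use descending induction on $j$. The twists along the holes act trivially on $V_j$, so $V_g$ is a module over $PB_{2g}$. A curve of $S_g$ that surrounds two or three holes is nonseparating in $\Sigma$, unless it surrounds just two partners $p_i,p_i'$. In that case its twist is $(\tau_{a_i}\tau_b)^6$ for some $b$ dual to $a_i$, and it acts trivially on $V_g$ by lemma \ref{calc}(iii). Lemma \ref{planar} therefore settles the case $j=g$.

Let $j<g$, let $a,b$ be as above and set $\sigma=(T_aT_b)^3$. By (G), a submodule of $V_j$ that is killed by $e_a$ has trivial action. So we are done if $U$ contains a nonzero submodule of this kind, and we assume that it does not. By induction, $e_aU\subset V_{j+1}$ contains a submodule $L_0\simeq P_i(S_{j+1})$. Conjugation by $\sigma$ preserves the image of $\Mod(S_{j+1})$ and does not change its action on $H'$. Hence $\sigma:L_0\rightarrow e_aU$ is a homomorphism of $\Mod(S_{j+1})$-modules. One of the two modules $(1\pm\sigma)L_0$ is nonzero; call it $L$. Then $L\simeq P_i(S_{j+1})$, and $\sigma$ acts on $L$ by $\pm1$ by lemma \ref{calc}(iii).

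Suppose that $\sigma=1$ on $L$. Then $e_ae_bL=0$ by lemma \ref{calc}(iii), and $e_bL=0$ by lemma \ref{calc}(i). The group $\Mod(S_{j+1})$ preserves $L$ and is transitive on the curves dual to $a$, so all the twists along these curves fix $L$ pointwise. By (G), applied with $a$ among the generating curves, $L$ is a $\Mod(S_j)$-submodule. It is killed by $e_a$, contrary to our assumption.

Hence $\sigma=-1$ on $L$, which by lemma \ref{calc}(iii) means that $L$ is admissible. By proposition \ref{cut}(i) it generates a finite-dimensional module $N\subset U$ with $e_aN=L$. Let $M$ be a simple submodule of $N$. Then $e_aM$ is a nonzero submodule of $L$, so $e_aM=L$. By (\ref{prim}) and proposition \ref{cut}(iii), $M\simeq P_{i+1}(S_j)$.
\end{proof}

\section{The irreducible quadratic representations}\label{last}

We now prove theorem \ref{main}. By theorem \ref{TL} we have $k\leq5$, and we go through the five cases. For $k=3,4,5$ it suffices to exhibit as many inequivalent irreducible quadratic representations as corollary \ref{count} allows. The mapping class group of the closed surface is the quotient of $\Gamma$ by the subgroup generated by the boundary twist and the elements $\tau_x\tau_{x'}^{-1}$, where $x,x'$ are nonseparating and bound a pair of pants with $\partial\Sigma$. In each case we also decide which representations descend to this quotient.

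\begin{itemize}[leftmargin=*]
\item \underline{$k=1$}: This is theorem \ref{unip}. The $P_i$ are quadratic and pairwise inequivalent, and they all descend.

\item \underline{$k=2$}: Here $\rho(\tau_c)^2=1$. The squares of the nonseparating twists generate the kernel of $\Gamma\rightarrow\Sp_{2g}(\FF_2)$ (see \cite{Hu}), so $\rho$ factors through this finite group, and it descends. Conversely, a nontrivial projective representation of $\Sp_{2g}(\FF_2)$ sends a transvection to an element of order 2, so it is quadratic.

\item \underline{$k=3$}: Set $A=H_1(\Sigma;\FF_3)$. For each primitive cube root of unity $\zeta$, the group $A\rtimes\Sp(A)$ has a projective Weil representation on the functions $\FF_3^g\rightarrow\CC$ (see \cite{Ge}). The subgroup $A$ acts faithfully and irreducibly, and the transvection along $a_1$ acts as multiplication by $\zeta^{x_1^2}$. The even and the odd functions form irreducible representations $W^{+}$ and $W^-$ of $\Sp(A)$, which descend.

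Let $\chi:\Gamma\rightarrow H_1(\Sigma;\ZZ)$ be the Chillingworth crossed homomorphism, which records the change of winding numbers (see \cite{Tr}). The element $\chi(\tau_c)$ is a multiple of the class $[c]$, and $\chi(\tau_x\tau_{x'}^{-1})=\pm2h[x]$ if $x$ and $x'$ cobound a subsurface of genus $h$. We define $W^{\circ}$ by composing the Weil representation with the homomorphism $f\mapsto(\chi(f)\bmod 3,\,f_*)$. The image of $\tau_c$ is conjugate to the transvection along $c$ by an element of $A$, so $W^{\circ}$ is quadratic. Taking $h=1$, we see that the image of $\Gamma$ contains $A$, so $W^{\circ}$ is irreducible. Taking $h=g-1$, we see that $W^{\circ}$ descends if and only if $g\equiv1\pmod3$.

The three dimensions are distinct. In each of the three representations the eigenvalue $\zeta$ has larger multiplicity than the eigenvalue $1$, so $\zeta$ is determined by the projective representation. We thus have six inequivalent representations.

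\item \underline{$k=4$}: Let $\Theta$ be the $SU(2)$ quantum representation of level one of the closed surface, denoted by $V_6$ in \cite{BHMV}. It is the action on theta functions of order two, and its image is finite. Given a pants decomposition, it has a basis indexed by the colourings of the curves by $0$ and $1$ with even sum on each pair of pants. The twist along one of these curves acts by $1$ on the colour $0$ and by a chosen primitive fourth root of unity on the colour $1$. The twists along $a_1,\dots,a_g$ have one-dimensional joint eigenspaces, and the twist along $b_i$ mixes any two of them that differ only in the colour of $a_i$. So $\Theta$ is irreducible of dimension $2^g$.

An equivalence between the representations given by the two roots of unity would exchange the colours $0$ and $1$ on every nonseparating curve. This is impossible, since the pair of pants bounded by $c_1,c_3,d$ admits the colouring $(0,0,0)$ but not $(1,1,1)$. We thus have two inequivalent representations.

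\item \underline{$k=5$}: Let $F^0$ and $F^2$ be the $SO(3)$ quantum representations $V_5$ of \cite{BHMV}, with $\partial\Sigma$ coloured by $0$ and by $2$ respectively. They have bases indexed by the colourings by $0$ and $2$ in which no pair of pants has exactly one nonzero colour. The twists act by $1$ on the colour $0$ and by a chosen primitive fifth root of unity $\theta$ on the colour $2$. These representations are irreducible (see \cite{GM}, \S3), and the Verlinde formula gives the dimensions stated in theorem \ref{main}, which are distinct for $g\geq3$.

The multiplicity of the eigenvalue $1$ of a nonseparating twist is the corresponding dimension in genus $g-1$, which is less than half the total. Hence $\theta$ is determined by the projective representation, and we have eight inequivalent representations. The representation $F^0$ is that of the closed surface. In $F^2$, a pair of pants bounded by $x$, $x'$ and $\partial\Sigma$ admits the colouring $(0,2,2)$. So $T_x\neq T_{x'}$, and by the uniqueness of these lifts $F^2$ does not descend.
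\end{itemize}

This completes the proof of theorem \ref{main}.

\begin{proof}[Proof of corollary \ref{maincor}]
If all the composition factors of a finite-dimensional quadratic representation were lines, its image would be solvable. It would then be trivial, since $\Gamma$ is perfect, and the representation would not be quadratic. So some factor has dimension greater than one. This factor is quadratic with the same $t$, whence $k\leq5$. For the second statement we have $k\neq1$, and the representations with $k=2,3,4$ have finite image.
\end{proof}

\end{document}
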